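\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Ot}{\widetilde O}
\newcommand{\Gap}{\operatorname{Gap}}
\newcommand{\nnz}{\operatorname{nnz}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sub}{\operatorname{sub}}
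\newcommand{\pa}{\operatorname{par}}

\title{\textbf{Optimal Matvec Rates for Matrix Games\\ with Near-Linear Memory and Work per Query}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Finding an $\eps$-equilibrium of a simplex--simplex or ball--simplex matrix game takes $\widetilde\Theta(\eps^{-2/3})$ matrix-vector queries in high dimension, with or without randomization. It has been open whether this rate improves the running time of the $\eps^{-1}$ methods of Nemirovski and Nesterov, and whether it is compatible with their memory use. We answer both questions affirmatively. For an $m\times n$ matrix whose products cost $W\ge m+n$ operations, our randomized algorithm uses
\[
 \Ot(\eps^{-2/3})\ \text{queries and depth},\qquad
 \Ot(W\eps^{-2/3}+\eps^{-2})\ \text{work},\qquad
 \Ot(m+n+\eps^{-4/3})\ \text{memory}.
\]
A different parameter choice gives work $\Ot(W\eps^{-2/3}+W^{3/4}\eps^{-1})$. The method also applies to two-player zero-sum extensive-form games, where it lowers the accuracy dependence of the number of tree traversals from $\eps^{-1}$ to $\eps^{-2/3}$ on large trees. The matvec algorithm stores only the inverse of a small sampled core. The proof uses a fractional Sobolev estimate for an anchored proximal trajectory to show that $\Ot(\eps^{-2/3})$ row and column changes keep this core a good preconditioner for the whole run.
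\end{abstract}

\section{Introduction}\label{sec:introduction}
We study the total computational cost of solving
\[
  \min_{x\in\cX}\max_{y\in\cY}y^\top Ax,\qquad A\in\R^{m\times n},
\]
when $A$ is available only through queries $(x,y)\mapsto(Ax,A^\top y)$. The maximizer plays in the simplex $\Delta_m$. The minimizer plays in the simplex $\Delta_n$, as in normal-form zero-sum games, or in the Euclidean ball $\mathbb B_2^n$, as in margin maximization. Payoffs lie in $[-1,1]$, and the goal is a feasible pair with saddle-point gap at most $\eps$. Put $N=m+n$, and let $W\ge N$ bound the work needed to answer one query.

\paragraph{The benchmark and the efficiency question.}
The methods of Nemirovski and Nesterov use $\Ot(\eps^{-1})$ queries, $\Ot(W\eps^{-1})$ work, and $O(N)$ memory \cite{Nemirovski04,Nesterov05}. Karmarkar, O'Carroll, and Sidford reduced the query count to $\Ot(\eps^{-2/3})$ \cite{KOS25,KOS26}. This is optimal up to logarithms for deterministic algorithms, by Kornowski and Shamir \cite{KS26}, and for randomized algorithms, by Wu and Fang \cite{WF26}.

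These results do not charge for computation between queries. The algorithm of \cite{KOS26} builds an explicit approximation of $A$ from its past queries. In factored form, an approximation of rank $\eps^{-2/3}$ occupies $N\eps^{-2/3}$ words. Multiplying by it once per query already costs $N\eps^{-4/3}$ operations, which is slower than the classical methods when $W$ is close to $N$. Karmarkar et al.\ leave improvements in running time, memory, and parallel depth open, and Wu and Fang note that their lower bounds do not address these resources.

\paragraph{The result.}
We attain the optimal query count with $\Ot(N+\eps^{-4/3})$ memory, the same amortized work per query, and polylogarithmic depth per query (Theorem~\ref{thm:main}). Thus, for $N\ge\eps^{-4/3}$, a step costs no more than a classical step up to logarithms, and the number of steps falls from $\eps^{-1}$ to $\eps^{-2/3}$. In all dimensions we obtain work
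\[
  \Ot\bigl(W\eps^{-2/3}+W^{3/4}\eps^{-1}\bigr),
\]
a gain of $\min\{\eps^{-1/3},W^{1/4}\}$ over the classical bound. Table~\ref{tab:comparison} gives a comparison. Since our algorithm is randomized, its query optimality rests on \cite{WF26}.

Theorem~\ref{thm:efg} obtains the same gain for extensive-form games of arbitrary depth. Corollary~\ref{cor:chebyshev} applies the main theorem to $\ell_\infty$ regression on a subspace of $\R^m$ with a fast orthogonal projector. At constant relative accuracy it gives work $\Ot(m^{4/3})$, where the classical methods give $\Ot(m^{3/2})$.

\begin{table}[t]
\centering
\small
\setlength{\belowcaptionskip}{8pt}
\caption{Cost of reaching gap $\eps$, with logarithms suppressed. The first three methods read rows or columns of an explicit matrix, and for them $W=N+\nnz(A)$. The others use only matvec queries.}\label{tab:comparison}
\begin{tabular}{@{}llll@{}}
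\toprule
Method & Queries & Total work & Memory\\
\midrule
Sampling \cite{GK95,CHW12} & --- & $N\eps^{-2}$ & $N$\\
Variance reduction \cite{CJST19} & --- & $W+\sqrt{WN}\,\eps^{-1}$ & $N$\\
Ball acceleration ($\ell_2$--$\ell_1$) \cite{ACJJS21} & --- & $W\eps^{-2/3}+n\eps^{-2}$ & $N$\\
\midrule
Nemirovski, Nesterov \cite{Nemirovski04,Nesterov05} & $\eps^{-1}$ & $W\eps^{-1}$ & $N$\\
Karmarkar et al.\ \cite{KOS26} & $\eps^{-2/3}$ & left open & left open\\
Lower bounds \cite{KS26,WF26} & $\eps^{-2/3}$ & --- & ---\\
\midrule
\textbf{This paper} (Corollary~\ref{cor:rates}) & $\boldsymbol{\eps^{-2/3}}$ & $\boldsymbol{W\eps^{-2/3}+\eps^{-2}}$ & $\boldsymbol{N+\eps^{-4/3}}$\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Why a small core suffices.}
Let $k\approx\eps^{-2/3}$. We take $\Ot(k)$ proximal steps of typical size $\sqrt k$. Newton's method reduces each step to systems in $I+B^\top B$, where $B$ is a centered copy of $A$ scaled by the current strategies, and $\|B\|_F^2\le k$. Sampling $\Ot(k)$ rows and then $\Ot(k)$ columns reduces such a system to a small core. The long sampled rows are never stored, because multiplying by them is itself one query.

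\paragraph{Why the core survives a moving geometry.}
Reading a fresh core at every step would cost about $k^2$ queries. We instead give each row and column one random seed for the whole run. The core then needs attention only where a sampled weight changes by a constant factor. The usual bound on the sum of squared step lengths does not control these changes, since many short steps can add up to a long drift. Following the multi-point idea of \cite{KOS26}, we anchor each step to moving averages at all time scales. This bounds a discrete $H^{1/2}$ seminorm of the trajectory, and Lemma~\ref{lem:lazy} deduces that the total mass of all constant-factor changes is polylogarithmic. Random rounding keeps the trajectory independent of the seeds.

\paragraph{Organization.}
Section~\ref{sec:related} discusses earlier work, and Section~\ref{sec:model} states the results. Section~\ref{sec:inputs} collects preliminaries. Section~\ref{sec:trajectory} analyzes an ideal trajectory, and Section~\ref{sec:newton} reduces its simulation to linear systems. Section~\ref{sec:core} solves these systems and completes the proofs. Section~\ref{sec:scope} describes what remains open.

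\section{Related Work}\label{sec:related}
\paragraph{Matrix-vector complexity.}
The closest work is \cite{KOS25,KOS26}. From it we take proximal steps whose size is chosen by bisection, the stability of the local geometry during a short step, and anchors at several time scales. The $T^{-3/2}$ rate for large proximal steps goes back to Monteiro and Svaiter \cite{MS12}. We replace the learned approximation of $A$ in \cite{KOS26} by a persistent sample, and we use the anchors to bound the number of changes to that sample.

\paragraph{Running times for explicit games.}
The first three methods in Table~\ref{tab:comparison} gain from reading a row more cheaply than computing a full product. That advantage disappears for an implicit matrix. Coordinate methods give further gains when all rows and columns have small norms \cite{CJST20}, and \cite{CJJS24} improves the bounds for tall dense matrices. Consider, however, a large square game with $O(N)$ nonzero entries, including a full row and a full column. For such a game none of these bounds improves on $N/\eps$, whereas ours is $\Ot(N\eps^{-2/3})$.

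For extensive-form games, first-order methods on the sequence form \cite{vS96} attain the rate $\eps^{-1}$ \cite{HGPS10}. With the entropy on pure strategies they use $O(\Theta/\eps)$ linear-time iterations, where $\Theta$ is the logarithm of the number of pure strategy pairs \cite{FLLK22,FKF24}. We use the same regularizer.

\paragraph{Randomized linear algebra.}
Nested preconditioning by row and column sketches is developed by Derezi\'nski, Musco, and Yang \cite{DMY25}. Lee and Sidford maintain sampled inverses under slowly changing weights, and add noise to hide the samples from later iterates \cite{LS15}. Rounding to a randomly shifted grid for this purpose is an idea of Saks and Zhou \cite{SZ99}. The Hessian stability in Lemma~\ref{lem:geometry} is a form of generalized self-concordance \cite{Bach10}, and the chaining in Lemma~\ref{lem:lazy} is of Rademacher--Menshov type.

\section{Models and Main Results}\label{sec:model}

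\subsection{Matrix games and computational cost}
In an $\ell_1$--$\ell_1$ game, $\cX=\Delta_n$, $\cY=\Delta_m$, and $|A_{ij}|\le1$. In an $\ell_2$--$\ell_1$ game, $\cX=\mathbb B_2^n$, $\cY=\Delta_m$, and each row of $A$ has Euclidean norm at most one. We allow a known vector $b\in[-1,1]^m$ in the payoff and define
\[
 \Gap(x,y):=\max_{y'\in\cY}(y')^\top(Ax+b)-\min_{x'\in\cX}y^\top(Ax'+b).
\]
The usual problem has $b=0$. A query returns $(Ax,A^\top y)$ for arbitrary real vectors $x,y$.

We count operations on real numbers: arithmetic, comparison, floor, square root, exponential, logarithm, and drawing a uniform or Gaussian variable. Memory is the number of stored reals, excluding the oracle. Depth is the length of the longest chain of dependent operations and queries. For an integer parameter $k\ge1$ and $\eps\in(0,1)$, put
\[
 Q:=k+\frac1{\eps\sqrt k},\qquad \Lambda:=\log(4Nk/\eps).
\]
The notation $\Ot$ hides a fixed power of $\Lambda$.

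\subsection{Extensive-form games}
The sequence form of a two-player zero-sum game with perfect recall has the following structure \cite{vS96}. Each player has a rooted tree of \emph{sequences}, with root $\emptyset$. The other sequences are partitioned into \emph{information sets} $I$, and all members of $I$ have the same parent sequence $\pa(I)$. The strategy set is
\[
 \Bigl\{x\ge0:\ x_\emptyset=1,\ \ \textstyle\sum_{j\in I}x_j=x_{\pa(I)}\text{ for all }I\Bigr\}.
\]
It is the convex hull of its zero--one points, the reduced pure strategies. Call these sets of points $\cV_x\subseteq\R^n$ and $\cV_y\subseteq\R^m$. The expected payoff is $y^\top Ax$, and $A$ has at most one nonzero entry per leaf of the game tree. If terminal payoffs lie in $[-1,1]$, then $|A_{ij}|\le1$ and $|y^\top Ax|\le1$ for all strategies. Here $A$ is given explicitly, $b=0$, and $W:=N+\nnz(A)$ is at most a constant times the size of the game tree.

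\subsection{Main theorems}

\begin{theorem}[Matvec access]\label{thm:main}
For either matrix-game geometry and every $k\ge1$, a randomized algorithm returns a feasible pair with gap at most $\eps$ with probability at least $2/3$. It uses $\Ot(Q)$ queries, $\Ot(Q(N+k^2))$ other operations, $\Ot(N+k^2)$ memory, and depth $\Ot(Q)$.
\end{theorem}

\begin{corollary}[Work, memory, and depth]\label{cor:rates}
Suppose a query costs work $W\ge N$.
\begin{enumerate}[label=(\alph*)]
\item With $k=\lceil\eps^{-2/3}\rceil$, the algorithm has query count and depth $\Ot(\eps^{-2/3})$, work $\Ot(W\eps^{-2/3}+\eps^{-2})$, and memory $\Ot(N+\eps^{-4/3})$.
\item With $k=\lceil\min\{\eps^{-2/3},\sqrt W\}\rceil$, it has work $\Ot(W\eps^{-2/3}+W^{3/4}\eps^{-1})$ and memory $\Ot(W)$.
\end{enumerate}
\end{corollary}

Both parts follow by substitution. For an explicit matrix one may take $W=N+\nnz(A)$. Wu and Fang prove that every randomized algorithm needs $\widetilde\Omega(\eps^{-2/3})$ queries when $m$ and $n$ exceed a constant multiple of $\eps^{-2/3}$ \cite{WF26}. In that range the query count in (a) is optimal up to logarithms.

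\begin{theorem}[Extensive-form games]\label{thm:efg}
Let $\Theta:=\log(2|\cV_x||\cV_y|)$. A randomized algorithm finds strategies with gap at most $\eps$, with probability at least $2/3$, using $\Ot(W)$ memory and
\[
 \Ot\bigl(\Theta\,(W\eps^{-2/3}+W^{3/4}\eps^{-1})\bigr)
\]
operations. In particular, if $W\ge\eps^{-4/3}$, the cost is that of $\Ot(\Theta\eps^{-2/3})$ traversals of the game tree.
\end{theorem}

The gap of a pair can be computed with one query or traversal. Repetition therefore lowers the failure probability in both theorems to any desired level at logarithmic cost.

\begin{corollary}[Chebyshev regression]\label{cor:chebyshev}
Let $P$ be the orthogonal projector onto a subspace $\mathcal U\subseteq\R^m$, and let $f\in\R^m$. With probability at least $2/3$, one can find a $(1+\eps)$-approximate minimizer of $\|u-f\|_\infty$ over $u\in\mathcal U$ using $\Ot(m^{1/3}\eps^{-2/3})$ products with $P$ and $\Ot(m^{4/3}\eps^{-2/3}+m\eps^{-2})$ other operations.
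\end{corollary}

Methods with $m^{1/3}$ iterations, such as \cite{EV19}, solve a newly weighted least-squares problem in each iteration. Here the projector is fixed. If $\mathcal U$ is spanned by any set of discrete Fourier modes, for example, each product costs $O(m\log m)$.

\section{Probabilistic and Geometric Preliminaries}\label{sec:inputs}
Write $G\approx_aG'$ for $a^{-1}G'\preceq G\preceq aG'$. For scalars and vectors the same symbol denotes coordinatewise comparison. Besides standard scalar tail bounds, we import two facts.

\begin{proposition}[Matrix Chernoff bound \cite{Tropp12}]\label{prop:chernoff}
Let $X_i$ be finitely many independent positive semidefinite $r\times r$ matrices. Suppose each is either deterministic or has norm at most $1/\mu$ almost surely. Then $G=I+\sum_iX_i$ satisfies $G\approx_2\E G$ with probability at least $1-2re^{-\mu/8}$.
\end{proposition}
This is Theorem 1.1 of \cite{Tropp12} after conjugating by $(\E G)^{-1/2}\preceq I$ and splitting the deterministic terms into small pieces.

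\begin{proposition}[Randomized coordinate descent \cite{LL10}]\label{prop:cd}
Let $G\succ0$. Choose $i$ with probability $G_{ii}/\tr G$, and minimize $\frac12u^\top Gu-r^\top u$ over the coordinate $u_i$. This multiplies $\|u-G^{-1}r\|_G^2$ in expectation by at most $1-\lambda_{\min}(G)/\tr G$.
\end{proposition}

We equip each strategy set with a convex potential $\psi$, a seminorm $\|\cdot\|_*$, a positive weight vector $p(\theta)$, and a feature map $\Phi(\theta)$. Square roots of vectors are coordinatewise.

\paragraph{Polytope blocks.}
For a simplex or a sequence-form polytope with vertex set $\cV$, let
\[
 \psi(\theta)=\log\sum_{v\in\cV}e^{\langle\theta,v\rangle},\qquad
 \|\theta\|_*=\max_{v\in\cV}|\langle\theta,v\rangle|,\qquad
 p_v(\theta)=e^{\langle\theta,v\rangle-\psi(\theta)},\qquad
 \Phi=2\sqrt p.
\]

\paragraph{The ball block.}
Pad $A$ with zero columns so that $n$ is a power of two. Let
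\[
 \psi(\theta)=\sqrt{1+\|\theta\|_2^2},\qquad
 \|\theta\|_*=\|\theta\|_2,\qquad
 p(\theta)=\frac{\one}{n\,\psi(\theta)}\in\R^n,\qquad
 \Phi=(2\sqrt p,\nabla\psi).
\]

On $\cZ=\cX\times\cY$, add the potentials, add the squared seminorms, and concatenate the weights and features. Let $\|\cdot\|$ be dual to $\|\cdot\|_*$. Define
\begin{gather*}
 z(\theta)=\nabla\psi(\theta)\in\cZ,\qquad H(\theta)=\nabla^2\psi(\theta),\qquad
 d(\theta,\theta')=\|\Phi(\theta)-\Phi(\theta')\|_2\le4,\\
 D(u\,\|\,\theta)=\psi^*(u)+\psi(\theta)-\langle\theta,u\rangle\ge0,
\end{gather*}
where $\psi^*$ is the convex conjugate. Since $\psi^*\le0$ on $\cZ$, we have $D(u\|0)\le\psi(0)$ there. Also $\|\theta\|_*\le\|\theta\|_1$, and hence $\|h\|_\infty\le\|h\|$.

Put $J(x,y)=(A^\top y,-Ax)$ and $g(z)=Jz-(0,b)$. The matrix $J$ is skew-symmetric. Our normalizations give, for $z,u\in\cZ$,
\begin{equation}\label{eq:operator}
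 \|Jh\|_*\le\|h\|,\qquad \|g(z)\|_*\le3,\qquad \|z-u\|\le3.
\end{equation}
Moreover, $\Gap(z)=\max_{u\in\cZ}\langle g(z),z-u\rangle$, and the expression being maximized is affine in $z$.

\begin{lemma}[Geometry]\label{lem:geometry}
Let $z=z(\theta)$ and $z'=z(\theta')$.
\begin{enumerate}[label=(\alph*)]
\item $h^\top H(\theta)h\le\|h\|_*^2$ for all $h$, and $\|z-z'\|^2\le\langle\theta-\theta',z-z'\rangle$. In particular, $\|z-z'\|\le\|\theta-\theta'\|_*$.
\item $\|z-z'\|^2\le d(\theta,\theta')^2\le8D(z\|\theta')\le4\|\theta-\theta'\|_*^2$.
\item If $\|\theta-\theta'\|_*\le r$, then $p(\theta)\approx_{e^{3r}}p(\theta')$ and $H(\theta)\approx_{e^{3r}}H(\theta')$.
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to treat one block. On a polytope, $H$ is the covariance of $v\sim p$. On the ball, with $\nu=\psi(\theta)\ge1$,
\[
 H=\nu^{-1}(I-zz^\top),\qquad \nu^{-3}I\preceq H\preceq\nu^{-1}I.
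\]
This proves the first claim of (a). We have $z-z'=\bar H(\theta-\theta')$, where $\bar H$ is the average of $H$ on the segment. Cauchy--Schwarz for $\bar H$ proves the second claim. The last inequality of (b) follows from (a) by Taylor's formula.

On a polytope, $\|z-z'\|\le\|p-p'\|_1\le2\|\sqrt p-\sqrt{p'}\|_2$, and $D(z\|\theta')=\mathrm{KL}(p\|p')\ge\|\sqrt p-\sqrt{p'}\|_2^2$. On the ball, $\psi^*(z)=-1/\nu$ and $(z,1/\nu)$ is a unit vector. Therefore
\[
 2D(z\|\theta')=\nu'\bigl(\|z-z'\|_2^2+(1/\nu-1/\nu')^2\bigr)
 \ge\|z-z'\|_2^2+(\nu^{-1/2}-\nu'^{-1/2})^2.
\]
This proves (b).

The claim about $p$ in (c) is immediate. For $H$, it suffices to bound the derivative of $h^\top Hh$ in direction $u$ by $3\|u\|_*\,h^\top Hh$ in absolute value. On a polytope this derivative is $\E[\langle h,v-z\rangle^2\langle u,v-z\rangle]$, so the bound holds. On the ball it is
\[
 -\nu^{-1}\langle z,u\rangle\,h^\top Hh-2\nu^{-1}\langle z,h\rangle\,h^\top Hu.
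\]
Now use $|\langle z,h\rangle|\le\nu^{3/2}\|h\|_H$ and $|h^\top Hu|\le\nu^{-1/2}\|h\|_H\|u\|_2$.
\end{proof}

We will also use the following elementary implication for positive numbers:
\begin{equation}\label{eq:jump}
 a\not\approx_2a'\quad\Longrightarrow\quad a+a'\le18\bigl(\sqrt a-\sqrt{a'}\bigr)^2.
\end{equation}

\section{An Anchored Proximal Trajectory}\label{sec:trajectory}

\subsection{Proximal points}
For an anchor $\alpha\in\R^N$ and a step size $\eta>0$, define the residual
\[
 R(\theta):=\theta-\alpha+\eta\,g(z(\theta)).
\]

\begin{lemma}[Residual bounds]\label{lem:residual}
The map $R$ has a unique zero $\theta^\eta$. With $z^\eta=z(\theta^\eta)$, every $\theta$ satisfies
\[
 \|z(\theta)-z^\eta\|\le\|R(\theta)\|_*,\qquad
 \frac{\|R(\theta)\|_*}{1+\eta}\le\|\theta-\theta^\eta\|_*\le(1+\eta)\|R(\theta)\|_*.
\]
For a fixed anchor, $\|\theta^\eta-\theta^{\eta'}\|_*\le3(1+\eta)|\eta-\eta'|$.
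\end{lemma}
\begin{proof}
Brouwer's theorem, applied to $u\mapsto z(\alpha-\eta g(u))$ on $\cZ$, gives a zero. Then
\begin{equation}\label{eq:residual}
 R(\theta)=\theta-\theta^\eta+\eta J(z(\theta)-z^\eta).
\end{equation}
Pair this identity with $z(\theta)-z^\eta$. Skew-symmetry and Lemma~\ref{lem:geometry}(a) give the first inequality. Uniqueness and the two-sided bound follow from \eqref{eq:residual} and \eqref{eq:operator}. Finally, $R(\theta^{\eta'})=(\eta-\eta')g(z^{\eta'})$.
\end{proof}

\subsection{The ideal trajectory}
Let $\rho=1/50$, and let $c\in(0,\rho]$ be a universal constant fixed in Lemma~\ref{lem:trial}. Let $C_0$ be sufficiently large in terms of $c$. For an integer $L\ge0$, set
\[
 \Gamma=1+(L+1)\psi(0),\qquad T=\lceil C_0\Gamma Q\rceil,\qquad \zeta=\frac c{100kT},\qquad \eta_0=\frac c8.
\]
For extensive-form games take $L=0$, so that $T=O(\Theta Q)$. For matrix games take the least $L$ with $2^L>T$. In that case $\psi(0)=O(\Lambda)$, so $L=O(\Lambda)$ and $T=\Ot(Q)$.

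Put $\lambda_\ell=2^{-\ell}$ for $0\le\ell\le L$, and $Z=\sum_\ell\lambda_\ell\in[1,2]$. Start from $\theta_0=0$ and $\alpha_{\ell,0}=0$. For $t=1,\dots,T$, perform the following steps.
\begin{enumerate}
\item Use the anchor $\alpha_t=Z^{-1}\sum_\ell\lambda_\ell\alpha_{\ell,t-1}$. Draw $c_t$ uniformly from $[c/2,c]$, and call $\eta$ \emph{short} if $\eta\,d(\theta^\eta,\theta_{t-1})\le c_t$. Since $d\le4$, the value $\eta_0$ is short.
\item Let $\bar\eta_t=\min\{\sqrt k,2\eta_{t-1}\}$. If $\bar\eta_t$ is short, set $\eta_t=\bar\eta_t$. Otherwise bisect $[\eta_0,\bar\eta_t]$, keeping a short left endpoint and a right endpoint that is not short. Stop when the length is at most $\zeta$, and let $\eta_t$ be the left endpoint.
\item Draw $o_t$ uniformly from $[0,1]$. Obtain $\theta_t$ by rounding each coordinate of $\theta^{\eta_t}$ down to the grid $(\zeta/N)(\mathbb Z+o_t)$.
\item Set $z_t=z(\theta_t)$ and $\alpha_{\ell,t}=(1-\lambda_\ell)\alpha_{\ell,t-1}+\lambda_\ell\theta_t$ for each $\ell$.
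\end{enumerate}
The output is $\bar z=\sum_{t\ge1}\eta_tz_t/\sum_{t\ge1}\eta_t$.

Rounding moves $\theta^{\eta_t}$ by at most $\zeta$ in $\|\cdot\|_*$. Hence Lemma~\ref{lem:residual} gives
\begin{equation}\label{eq:step}
 \theta_t=\alpha_t-\eta_tg(z_t)+e_t,\qquad \|e_t\|_*\le2\sqrt k\,\zeta.
\end{equation}
By Lemmas~\ref{lem:geometry}(b) and~\ref{lem:residual}, the function $\eta\mapsto\eta\,d(\theta^\eta,\theta_{t-1})$ is $16k$-Lipschitz on $(0,\sqrt k]$. Writing $d_t=d(\theta_t,\theta_{t-1})$, we conclude that
\begin{equation}\label{eq:movement}
 \eta_td_t\le2c,\qquad\text{and}\qquad \eta_td_t\ge c/4\ \text{ unless }\eta_t=\bar\eta_t.
\end{equation}

\begin{proposition}[Gap and energy]\label{prop:energy}
The output satisfies $\Gap(\bar z)\le\eps$. If $2^L>T$, then also
\begin{equation}\label{eq:sobolev}
 \sum_{0\le s<t\le T}\frac{d(\theta_t,\theta_s)^2}{(t-s)^2}=O(\Gamma).
\end{equation}
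\end{proposition}
\begin{proof}
Set $\theta_s=0$ for $s<0$. Then $\alpha_t=\sum_{\tau\ge1}w_\tau\theta_{t-\tau}$, where
\[
 w_\tau=\frac1Z\sum_\ell\lambda_\ell^2(1-\lambda_\ell)^{\tau-1},\qquad
 \sum_\tau w_\tau=1,\qquad \sum_\tau\tau w_\tau\le L+1,\qquad w_1\ge\frac12.
\]
For $u\in\cZ$, the definition of $D$ gives
\[
 \langle\theta_s-\theta_t,z_t-u\rangle=D(u\|\theta_s)-D(u\|\theta_t)-D(z_t\|\theta_s).
\]
For each $\tau$, telescoping shows that $\sum_{t=1}^T[D(u\|\theta_{t-\tau})-D(u\|\theta_t)]\le\tau\psi(0)$. Pair \eqref{eq:step} with $z_t-u$ and sum over $t$. The errors contribute at most $6T\sqrt k\,\zeta\le1$, so
\begin{equation}\label{eq:master}
 \sum_{t=1}^T\eta_t\langle g(z_t),z_t-u\rangle+\sum_{t=1}^T\sum_{\tau\ge1}w_\tau D(z_t\|\theta_{t-\tau})\le\Gamma.
\end{equation}
Maximizing over $u$ gives $\Gap(\bar z)\le\Gamma/\sum_t\eta_t$. If $u$ is an equilibrium, the first sum is nonnegative. Hence the double sum is at most $\Gamma$, and in particular $\sum_td_t^2\le16\Gamma$.

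By \eqref{eq:movement},
\[
 \eta_t^{-2}\le k^{-1}+\tfrac14\eta_{t-1}^{-2}+16d_t^2/c^2.
\]
Summing gives $\sum_t\eta_t^{-2}\le\frac43T/k+O(\Gamma)\le4T/k$ when $C_0$ is large. Jensen's inequality now gives $\sum_t\eta_t\ge T\sqrt k/2$. Therefore $\Gap(\bar z)\le2\Gamma/(T\sqrt k)\le\eps$.

Finally, if $\tau\le2^L$, choose $\ell$ with $\tau\le2^\ell<2\tau$. That term alone shows $w_\tau\ge1/(8e\tau^2)$. Thus \eqref{eq:sobolev} follows from the bound on the double sum and Lemma~\ref{lem:geometry}(b).
\end{proof}

\subsection{Weights with small total change}
For matrix games we track the weights lazily. Put $q_0=p(\theta_0)$, and set
\[
 q_{t,i}=\begin{cases}q_{t-1,i},&\text{if }q_{t-1,i}\approx_2p_i(\theta_t),\\ p_i(\theta_t),&\text{otherwise.}\end{cases}
\]
For nonnegative vectors let $\chi(q,q'):=\sum_{i:\,q_i\ne q_i'}(q_i+q_i')$. This quantity satisfies the triangle inequality.

\begin{lemma}[Total change]\label{lem:lazy}
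If $2^L>T$, then $\sum_{t=1}^T\chi(q_{t-1},q_t)=O(L\Gamma)$.
\end{lemma}
\begin{proof}
We first show that every real sequence $f$ and all $0\le a<a'\le T$ satisfy
\begin{equation}\label{eq:chain}
 (f_{a'}-f_a)^2\le8L\,\mathcal S,\qquad
 \mathcal S:=\sum_{a\le s<t\le a'}\frac{(f_t-f_s)^2}{(t-s)^2}.
\end{equation}
For $0\le j\le L$, let $I_j$ consist of the first $\min\{2^j,a'-a+1\}$ integers of $[a,a']$. Let $\mu_j$ be the mean of $f$ on $I_j$. Then
\[
 \mu_j-\mu_{j-1}=\frac1{|I_{j-1}||I_j|}\sum_{s\in I_{j-1}}\ \sum_{t\in I_j\setminus I_{j-1}}(f_t-f_s).
\]
Every pair in this sum has $(t-s)^2\le|I_j|^2\le2|I_{j-1}||I_j|$. By Cauchy--Schwarz, $(\mu_j-\mu_{j-1})^2$ is at most twice the contribution of these pairs to $\mathcal S$. Different values of $j$ use disjoint pairs, so $(f_a-\mu_L)^2\le2L\mathcal S$. The same bound holds at the right endpoint, and \eqref{eq:chain} follows.

Fix a coordinate $i$, and take $f_t=\sqrt{p_i(\theta_t)}$. Let $a<a'$ be consecutive times at which this coordinate of $q$ is set, counting time zero. By \eqref{eq:jump}, the change at $a'$ costs at most $18(f_{a'}-f_a)^2$. Apply \eqref{eq:chain}. Different intervals $[a,a']$ again use disjoint pairs $s<t$. Summing over intervals and coordinates, and then using \eqref{eq:sobolev}, proves the lemma.
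\end{proof}

\section{From Proximal Steps to Linear Systems}\label{sec:newton}
A \emph{trial} is a pair $(t,\eta)$ examined in step 2, including the endpoints of the initial interval. There are $O(\Lambda T)$ trials. Fix one, and define
\[
 \hat\theta=\alpha_t-\eta g(z_{t-1}),\qquad H=H(\hat\theta),
\]
where $z_0=z(0)$. Call the trial \emph{stable} if $\eta\,d(\theta^\eta,\theta_{t-1})\le c$. Every short step size gives a stable trial. In a stable trial,
\begin{equation}\label{eq:predictor}
 \|\theta^\eta-\hat\theta\|_*=\eta\|J(z^\eta-z_{t-1})\|_*\le\rho.
\end{equation}

\subsection{Newton steps with a fixed Hessian}
Let $H=M^\top M$ with $M=\diag(M_x,M_y)$. Explicit factors are given in Section~\ref{sec:core}. Lemma~\ref{lem:geometry}(a) gives $\|Mh\|_2=\|h\|_H\le\|h\|_*$, and by duality $\|M^\top u\|\le\|u\|_2$. Put
\[
 B=\eta M_yAM_x^\top,\qquad
 S=\eta MJM^\top=\begin{pmatrix}0&B^\top\\-B&0\end{pmatrix}.
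\]
The operator norm of $B$ is at most $\eta$. Since $S$ is skew-symmetric, $(I+S)^{-1}$ and $S(I+S)^{-1}$ have operator norm at most one. The Woodbury identity reads
\begin{equation}\label{eq:woodbury}
 (I+\eta JH)^{-1}=I-\eta JM^\top(I+S)^{-1}M.
\end{equation}

\begin{lemma}[Contraction]\label{lem:newton}
Suppose the trial is stable and $\|\theta-\hat\theta\|_*\le3\rho$. Then $\theta^+=\theta-(I+\eta JH)^{-1}R(\theta)$ satisfies
\[
 \|\theta^+-\theta^\eta\|_H\le\tfrac14\|\theta-\theta^\eta\|_H,\qquad
 \|\theta^+-\theta^\eta\|_*\le\tfrac\eta4\|\theta-\theta^\eta\|_H.
\]
\end{lemma}
\begin{proof}
Let $\bar H$ be the average Hessian between $\theta$ and $\theta^\eta$. By \eqref{eq:predictor} and Lemma~\ref{lem:geometry}(c), $\bar H\approx_{e^{9\rho}}H$. Hence $H-\bar H=M^\top EM$ for some $E$ of operator norm at most $1/4$. By \eqref{eq:residual}, $R(\theta)=(I+\eta J\bar H)(\theta-\theta^\eta)$. Thus
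\[
 \theta^+-\theta^\eta=(I+\eta JH)^{-1}\eta J(H-\bar H)(\theta-\theta^\eta)
 =\eta JM^\top(I+S)^{-1}EM(\theta-\theta^\eta).
\]
This gives the second bound. Multiplying by $M$ gives the first.
\end{proof}

Call $(B_1,B_2)$ a \emph{preconditioning pair} if
\begin{equation}\label{eq:pair}
 I+B_1^\top B_1\approx_{32}I+B^\top B,\qquad
 I+B_2B_2^\top\approx_{32}I+B_1B_1^\top.
\end{equation}

\begin{lemma}[Two-level solving]\label{lem:solve}
Suppose \eqref{eq:pair} holds and $\|r\|_*\le\sqrt k$. Then $(I+\eta JH)^{-1}r$ can be computed to any accuracy $e^{-O(\Lambda)}$ in $\|\cdot\|_*$. This takes $O(\Lambda^2)$ products with $J,M,B,B_1$ or their transposes, and $O(\Lambda^2)$ solves with $I+B_2B_2^\top$ to relative accuracy $e^{-O(\Lambda)}$.
\end{lemma}
\begin{proof}
By \eqref{eq:woodbury}, it suffices to solve $(I+S)u=Mr=:(r_x,r_y)$. This system is equivalent to
\[
 (I+B^\top B)u_x=r_x-B^\top r_y,\qquad u_y=r_y+Bu_x.
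\]
If $G\approx_{32}G'$, the iteration $u\leftarrow u+\frac1{32}(G')^{-1}(f-Gu)$ for $Gu=f$ contracts the error in the $G$-norm by $1-32^{-2}$. Use it with the first relation in \eqref{eq:pair}. Apply the preconditioner through
\[
 (I+B_1^\top B_1)^{-1}=I-B_1^\top(I+B_1B_1^\top)^{-1}B_1,
\]
and solve the inner system by the same iteration with the second relation.

All four matrices in \eqref{eq:pair} have spectrum in $[1,O(k)]$. Each identity and each change of norm above therefore amplifies errors by at most a polynomial in $k$. In particular, applying a preconditioner with sufficiently small inverse-polynomial relative error preserves a constant contraction factor. So $O(\Lambda)$ iterations suffice at each level.
\end{proof}

\subsection{Simulating the ideal trajectory}
Fix a tolerance $\xi=e^{-O(\Lambda)}$, chosen in Lemma~\ref{lem:simulation}. An answer to a trial is \emph{valid} if it is a vector within $\ell_1$ distance $\xi$ of $\theta^\eta$, or if it is a rejection of a trial that is not stable.

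\begin{lemma}[Answering a trial]\label{lem:trial}
Given a preconditioning pair, a valid answer can be computed with $O(\Lambda)$ uses of Lemma~\ref{lem:solve}, $O(\Lambda)$ further queries, and $\Ot(N)$ further operations.
\end{lemma}
\begin{proof}
Start at $\hat\theta$ and take $O(\Lambda)$ Newton steps, each with error at most $\xi'$ in $\|\cdot\|_*$. Here $\xi'=e^{-O(\Lambda)}$ is sufficiently small. For matrix games we clip between steps, as described below. Let $\theta$ be the last iterate, without clipping. Return $\theta-R(\theta)$ if $\|R(\theta)\|_*\le\xi/(\sqrt kN^2)$, and reject otherwise. The maps $z(\cdot)$ and $\|\cdot\|_*$ take $O(N)$ operations; for the sequence form see Section~\ref{sec:efg}.

By \eqref{eq:residual}, a returned vector differs from $\theta^\eta$ by $\eta J(z^\eta-z(\theta))$. The entries of $J$ are at most one in absolute value. Lemma~\ref{lem:residual} therefore bounds the $\ell_1$ norm of this difference by $\xi$.

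It remains to show that a stable trial is not rejected. It suffices to keep the input of every step within distance $3\rho$ of $\hat\theta$, without increasing its $H$-distance to $\theta^\eta$. Then each residual has norm at most $4\rho(1+\eta)\le\sqrt k$, and Lemma~\ref{lem:newton} gives a final error $O(\sqrt k\,\xi')$ in $\|\cdot\|_*$. The final residual is $O(k\xi')$, which passes the test. Put $\delta=\theta^\eta-\hat\theta$, so that $\|\delta\|_*\le\rho$.

\emph{Matrix games.} We clip the displacement from $\hat\theta$ in each block. On a simplex, subtract its mean under $p(\hat\theta)$, and truncate each coordinate to $[-2\rho,2\rho]$. The centered version of $\delta$ lies in this box, and $\|\cdot\|_H^2$ is the variance under $p(\hat\theta)$. So the $H$-distance to $\delta$ does not increase. On the ball, split the displacement into its components parallel and orthogonal to $\hat\theta$, and project each onto the ball of radius $\rho$. The matrix $H$ is scalar on both subspaces, so again the distance does not increase. The clipped displacement has seminorm at most $2\sqrt2\rho\le3\rho$.

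\emph{Extensive-form games.} No clipping is needed. We claim that
\begin{equation}\label{eq:second-difference}
 \eta\|\delta\|_H\le\rho.
\end{equation}
Given this, the two bounds of Lemma~\ref{lem:newton} show by induction that every iterate is within $2\rho$ of $\theta^\eta$ in $\|\cdot\|_*$, as required.

For $t=1$ the claim follows from $\eta\le1$. Let $t\ge2$ and $\beta=\eta/\eta_{t-1}\le2$. Since $L=0$, we have $\alpha_t=\theta_{t-1}$, and \eqref{eq:step} gives
\[
 \delta-\beta e_{t-1}=(\theta^\eta-\theta_{t-1})-\beta(\theta_{t-1}-\theta_{t-2}).
\]
Work in one block, and let $p^+,p^0,p^-$ be the weights at $\theta^\eta,\theta_{t-1},\theta_{t-2}$. The function $f(v)=\langle\delta-\beta e_{t-1},v\rangle$ satisfies $|f|\le1$. For some constant $\gamma$,
\[
 f=\gamma+\log(p^+/p^0)-\beta\log(p^0/p^-).
\]
Let $\cG$ be the set of vertices where $p^+\approx_2p^0\approx_2p^-$, and put $h^2=d(\theta^\eta,\theta_{t-1})^2+d_{t-1}^2$. By \eqref{eq:jump}, $p^+(\cG^c)=O(h^2)$. On $\cG$ the three weights are comparable, so
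\[
 p^+(f-\gamma)^2=O\Bigl(\bigl(\sqrt{p^+}-\sqrt{p^0}\bigr)^2+\bigl(\sqrt{p^0}-\sqrt{p^-}\bigr)^2\Bigr).
\]
For independent $v,v'\sim p^+$ we obtain
\[
 \operatorname{Var}_{p^+}f=\tfrac12\E(f(v)-f(v'))^2\le2\sum_{\cG}p^+(f-\gamma)^2+4p^+(\cG^c)=O(h^2).
\]
Since $H\approx_2H(\theta^\eta)$, this gives $\|\delta\|_H\le O(h)+4\sqrt k\,\zeta$. Stability and \eqref{eq:movement} give $\eta h\le5c$. Hence $\eta\|\delta\|_H$ is at most an absolute constant times $c$. We fix $c$ small enough that \eqref{eq:second-difference} holds.
\end{proof}

The actual algorithm follows steps 1--4 with each $\theta^\eta$ replaced by the answer to its trial. A rejected step size is treated as not short.

\begin{lemma}[Exact simulation]\label{lem:simulation}
For a suitable $\xi=e^{-O(\Lambda)}$, there is an event of probability at least $0.99$, determined by the variables $(c_t,o_t)$, with the following property. As long as its answers are valid, the algorithm makes the same trials and produces the same $\eta_t,\theta_t$ as the ideal trajectory.
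\end{lemma}
\begin{proof}
Condition on the ideal trajectory before step $t$. The bisection can examine only a fixed set of $O(\sqrt k/\zeta)$ step sizes. A valid vector changes $\eta\,d(\theta^\eta,\theta_{t-1})$ by at most $2\sqrt k\,\xi$. The probability that $c_t$ is this close to any of the possible values is $O(k\xi/\zeta)$. Otherwise every comparison is correct. A valid rejection is always correct because $c_t\le c$.

Next, some coordinate of $\theta^{\eta_t}$ is within $\xi$ of the shifted grid with probability at most $2N^2\xi/\zeta$. Otherwise the rounding is unaffected. A union bound over $t$ finishes the proof when $\xi$ is a small constant multiple of $\zeta/(TkN^2)$.
\end{proof}

\section{From Linear Systems to Game Algorithms}\label{sec:core}

\subsection{A persistent core under matvec access}
We now supply the preconditioning pairs for matrix games. Fix a trial, and write $p=p(\hat\theta)=(p_x,p_y)$.

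\paragraph{Factors.}
On a simplex block let $\Pi=I-\one p^\top$, with $p$ restricted to that block. On the ball, with $x=\nabla\psi(\hat\theta)$ and $\nu=\psi(\hat\theta)$ computed in that block, let
\[
 \Pi_x=(I-xx^\top)^{1/2}=I-\tfrac{\nu}{\nu+1}xx^\top.
\]
If $\cX$ is a simplex, put $V=I$. If $\cX$ is the ball, let $V$ be the $\pm1$ Walsh--Hadamard matrix with its rows multiplied by independent random signs, drawn once. Then $VV^\top=nI$. In both cases $H=M^\top M$ for
\[
 M_x=\diag(p_x)^{1/2}V^\top\Pi_x,\qquad M_y=\diag(p_y)^{1/2}\Pi_y.
\]
Consequently,
\[
 B=\eta\diag(p_y)^{1/2}\bar A\diag(p_x)^{1/2},\qquad \bar A:=\Pi_yA\Pi_x^\top V.
\]
A product with $\bar A$ or $\bar A^\top$ takes one query and $O(N\log N)$ operations. Each $\Pi-I$ has rank at most one. Hence $\bar A-AV$ is a sum of two rank-one matrices, whose factors take $O(1)$ queries to compute.

\paragraph{Weights.}
Set $\hat q_i=q_{t-1,i}$ if $q_{t-1,i}\approx_8p_i$, and $\hat q_i=p_i$ otherwise. Thus $\hat q\approx_8p$. Reject the trial at once unless
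\begin{equation}\label{eq:pretest}
 \eta^2\chi(\hat q,q_{t-1})\le1.
\end{equation}
Such a rejection is valid. Indeed, in a stable trial $p\approx_2p(\theta^\eta)$, while always $q_{t-1}\approx_2p(\theta_{t-1})$. Every altered coordinate therefore has $p_i(\theta^\eta)\not\approx_2p_i(\theta_{t-1})$. By \eqref{eq:jump}, $\chi(\hat q,q_{t-1})\le9d(\theta^\eta,\theta_{t-1})^2\le\eta^{-2}$.

\paragraph{Samples.}
At the start of the run, draw independent uniform seeds $U_i\in[0,1]$ for all $N$ indices. Let $\sigma$ be a large constant multiple of $\Lambda^2$. The \emph{scale} of a trial is the integer power of two $\kappa$ with $\eta^2\le\kappa<2\eta^2$. Note that $\eta_0^2\le\kappa<2k$. Define
\[
 \pi_i=\min\{1,\sigma\kappa\hat q_i\},\qquad
 \omega_i=\frac{\hat q_i}{\pi_i}\,\mathbf 1\{U_i\le\pi_i\},
\]
and
\[
 B_1=\sqrt\kappa\diag(\omega_y)^{1/2}\bar A\diag(p_x)^{1/2},\qquad
 B_2=\sqrt\kappa\diag(\omega_y)^{1/2}\bar A\diag(\omega_x)^{1/2}.
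\]
For each scale, list the vectors $\omega$ used by successive trials of that scale, starting from $\omega=0$. A \emph{change} is a coordinate at which two consecutive vectors in a list differ.

\begin{lemma}[Quality and persistence of the sample]\label{lem:sample}
Fix all $(c_t,o_t)$, and consider the trials of the ideal trajectory that pass \eqref{eq:pretest}. With probability at least $0.9$, both of the following hold.
\begin{enumerate}[label=(\alph*)]
\item In each trial, $(B_1,B_2)$ is a preconditioning pair, and $\omega$ has $O(\sigma\kappa)$ nonzero entries.
\item The total number of changes over all scales is $\Ot(Q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The trials and their data $p,\hat q,\kappa,\Pi_x,\Pi_y$ are now fixed. In particular, they do not depend on the seeds or signs. There are $e^{O(\Lambda)}$ trials, so we may take union bounds over them.

For two simplices, $|\bar A_{ij}|\le4$. For the ball, $\bar A_{ij}$ is the inner product of a random sign vector with a fixed vector of norm at most two. By Hoeffding's inequality, $\bar A_{ij}^2=O(\Lambda)$ for all entries and trials with probability at least $0.99$. Condition on such signs.

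Each $\omega_i$ has mean $\hat q_i$, and is either deterministic or at most $1/(\sigma\kappa)$. The rows of $\bar A\diag(p_x)^{1/2}$ have squared norm $O(\Lambda)$. Thus the random rank-one terms of $B_1^\top B_1$ have norm $O(\Lambda/\sigma)$. Since $\kappa\hat q\approx_{16}\eta^2p$, Proposition~\ref{prop:chernoff} gives the first relation in \eqref{eq:pair}. Its scalar case gives $\|\omega_y\|_1=O(1)$ and the bound on the support.

Now condition on row seeds for which these estimates hold. The columns of $\sqrt\kappa\diag(\omega_y)^{1/2}\bar A$ have squared norm $O(\kappa\Lambda)$. The random terms of $B_2B_2^\top$ therefore also have norm $O(\Lambda/\sigma)$, and the second relation follows. Each of these estimates fails with probability at most $2Ne^{-\Omega(\sigma/\Lambda)}$. Hence (a) holds with probability at least $0.98$.

For (b), let two consecutive trials of scale $\kappa$ have weights $\hat q,\hat q'$ and times $t\le t'$. Coordinate $i$ can change only if $\hat q_i\ne\hat q_i'$ and $U_i\le\sigma\kappa\max\{\hat q_i,\hat q_i'\}$. By \eqref{eq:pretest} and the triangle inequality, the expected number of changes is at most
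\[
 \sigma\kappa\,\chi(\hat q,\hat q')\le4\sigma+\sigma\kappa\sum_{s=t}^{t'-1}\chi(q_{s-1},q_s).
\]
The first trial of the scale contributes $O(\sigma\kappa)$ in expectation. The scales sum to $O(k)$. By Lemma~\ref{lem:lazy}, the expected total is $O(\sigma\Lambda T+\sigma kL\Gamma)=\Ot(Q)$. Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a matrix $F$, put
\[
 K(F)=\begin{pmatrix}I&F^\top\\-F&I\end{pmatrix}.
\]
This matrix is always invertible, and the lower right block of its inverse is $(I+FF^\top)^{-1}$. The inverse agrees with the identity outside the indices of the nonzero rows and columns of $F$. If there are $\Ot(k)$ such indices, it occupies $\Ot(k^2)$ words. A rank-one change of $F$ changes $K(F)$ by rank at most two. The Woodbury identity then updates the inverse with $\Ot(k^2)$ operations in logarithmic depth.

For each scale $\kappa$, store its latest sample $\omega$ and the inverse of $K(F)$, where
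\[
 F=\sqrt\kappa\diag(\omega_y)^{1/2}AV\diag(\omega_x)^{1/2}.
\]
When a trial of this scale arrives, process its changes one at a time. Each alters one row or one column of $F$, and one query supplies the corresponding row or column of $AV$. Two further rank-one updates turn $F$ into $B_2$; they are undone after the trial. We can then solve systems in $I+B_2B_2^\top$ with $\Ot(k^2)$ operations. Products with $B$ and $B_1$ are computed by queries. Answer the trial using Lemma~\ref{lem:trial}.

Suppose the events of Lemmas~\ref{lem:simulation} and~\ref{lem:sample} both hold, which has probability greater than $2/3$. By induction, each trial of the algorithm is the next ideal trial and receives a valid answer. The output is therefore $\bar z$, whose gap is at most $\eps$ by Proposition~\ref{prop:energy}.

On these events there are $\Ot(Q)$ trials and $\Ot(Q)$ changes. Each takes $\Ot(1)$ queries and $\Ot(N+k^2)$ operations. Each also has depth $\Ot(1)$, since it consists of $\Ot(1)$ vector operations, fast Hadamard transforms, and products with or updates of a stored inverse. The memory holds $O(\Lambda)$ vectors of length $N$ and one inverse per scale. To make the resource bounds hold on every run, stop and return a fixed feasible pair whenever one would be exceeded.
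\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:chebyshev}]
Translating by $Pf$, assume $f\perp\mathcal U$. We may also assume $f\ne0$. Let $u_*$ be a minimizer and $\tau=\|u_*-f\|_\infty$. Then
\[
 \|u_*\|_2^2+\|f\|_2^2\le m\tau^2,\qquad \tau\le\|f\|_2.
\]
Among the $O(\log(2m))$ radii $r=2^i\|f\|_2\le2\sqrt m\|f\|_2$ with $i\ge0$, one lies in $[\sqrt m\,\tau,2\sqrt m\,\tau]$. For each radius, solve the admissible $\ell_2$--$\ell_1$ game
\[
 A=\begin{pmatrix}P\\-P\end{pmatrix},\qquad b=\frac1r\begin{pmatrix}-f\\f\end{pmatrix}
\]
to gap $\eps/(2\sqrt m)$ by Corollary~\ref{cor:rates}(a). Return the best of the resulting points $rPx$. For the distinguished radius the game has value $\tau/r$, so $\|rPx-f\|_\infty\le(1+\eps)\tau$.
\end{proof}

\subsection{A sampled core in sequence form}\label{sec:efg}
For extensive-form games, a fresh core can be read in one pass over $A$. We first factor the Hessian for one player, whose strategy is $x=\nabla\psi(\theta)$.

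Define, from the leaves upward,
\[
 Z_j=e^{\theta_j}\prod_{I:\,\pa(I)=j}Z_I,\qquad Z_I=\sum_{j\in I}Z_j.
\]
Then $\psi(\theta)=\log Z_\emptyset$. A pure strategy $v\sim p(\theta)$ is generated by independently choosing $j\in I$ with probability $Z_j/Z_I$ at each information set that the player's own choices reach \cite{FLLK22}. Thus $\psi$ and $x$ take $O(N)$ operations. So does $\|\cdot\|_*$, by two best-response recursions. So does $d$, because in each block
\[
 \bigl\langle\sqrt{p(\theta)},\sqrt{p(\theta')}\bigr\rangle
 =\exp\Bigl(\psi\bigl(\tfrac{\theta+\theta'}2\bigr)-\tfrac12\psi(\theta)-\tfrac12\psi(\theta')\Bigr).
\]

Let $\sub(j)$ consist of the sequence $j$ and its descendants, and let $\sub(I)=\bigcup_{j\in I}\sub(j)$. Write $I(j)$ for the information set containing $j$. Define the continuation vectors
\[
 a_j=\frac{x|_{\sub(j)}}{x_j},\qquad a_I=\frac{x|_{\sub(I)}}{x_{\pa(I)}},
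\]
where restriction sets all other coordinates to zero.

\begin{lemma}[Sequence-form factors]\label{lem:efg-factor}
Let $M_x$ have rows $\sqrt{x_j}\,(a_j-a_{I(j)})^\top$ for $j\ne\emptyset$. Define $M_y$ in the same way.
\begin{enumerate}[label=(\alph*)]
\item $H=M^\top M$, and products with $M$ and $M^\top$ take $O(N)$ operations.
\item $\|B\|_F^2\le\eta^2$.
\item Any submatrix of $B$ with at most $s$ rows and $s$ columns can be computed with $O(W+s^2)$ operations.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $a_\emptyset=x$, and $a_j-\sum_{I:\,\pa(I)=j}a_I$ is the $j$th coordinate vector. Summing over the sequences used by $v$ gives
\[
 v-x=\sum_I\ \sum_{j\in I}v_j\,(a_j-a_I).
\]
Reveal the choices in an order that puts ancestors first. Since $a_I=\sum_{j\in I}(Z_j/Z_I)a_j$, the terms indexed by $I$ are martingale differences. At most one $v_j$ in each information set is nonzero, and $\E v_j=x_j$. Hence the covariance of $v$ is $\sum_jx_j(a_j-a_{I(j)})(a_j-a_{I(j)})^\top$. A product with $M$ uses subtree sums, and a product with $M^\top$ uses sums over ancestors. This proves (a).

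Let $v$ and $w$ be independent pure strategies with means $x$ and $y$. Centering in each variable is an orthogonal projection in $L_2$, so
\[
 \|M_yAM_x^\top\|_F^2=\E\bigl[((w-y)^\top A(v-x))^2\bigr]\le\E\bigl[(w^\top Av)^2\bigr]\le1.
\]
This proves (b).

Each entry of $B$ is a known combination of four sums
\[
 \sum_{i\in Y}\sum_{j\in X}y_iA_{ij}x_j,
\]
where $X$ and $Y$ have the form $\sub(\cdot)$. For the requested submatrix, $O(s)$ such sets occur for each player. Any two sets of one player are nested or disjoint, so they form a forest. In one traversal, label each sequence with the smallest of these sets containing it, if there is one. Add each nonzero term $y_iA_{ij}x_j$ with two labels to the corresponding cell of an $O(s)\times O(s)$ table. Accumulating upward in one forest and then in the other produces all the required sums with $O(s^2)$ further operations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:efg}]
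Take $k=\lceil\min\{\eps^{-2/3},\sqrt W\}\rceil$ and $L=0$. We construct a preconditioning pair in each trial with fresh randomness. Every estimate below fails with probability at most $e^{-C\Lambda}$, where the constant $C$ can be made as large as needed.

A product with $B$ or $B^\top$ costs $O(W)$. Multiplying $B$ by $O(\Lambda)$ Gaussian vectors gives estimates $r_i\approx_2\|B_{i,:}\|_2^2$ for all rows, by the chi-squared tail bound. Keep row $i$ with probability $\pi_i=\min\{1,\sigma r_i\}$, scaled by $\pi_i^{-1/2}$, and call the result $B_1$. Then $\E[B_1^\top B_1]=B^\top B$, and each random term has norm at most $2/\sigma$. Proposition~\ref{prop:chernoff} gives the first relation in \eqref{eq:pair}. Its scalar case and Lemma~\ref{lem:efg-factor}(b) show that $B_1$ has $O(\sigma k)$ rows and $\|B_1\|_F^2=O(k)$.

Apply the same procedure to the columns of $B_1$. This gives a matrix $B_2$ that satisfies the second relation, has $O(\sigma k)$ rows and columns, and has $\|B_2\|_F^2=O(k)$. It is a rescaled submatrix of $B$, so Lemma~\ref{lem:efg-factor}(c) computes it with $\Ot(W+k^2)$ operations.

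The matrix $G=I+B_2B_2^\top$ has $\lambda_{\min}(G)\ge1$ and $\tr G=O(\sigma k)$. By Proposition~\ref{prop:cd} and Markov's inequality, $O(\sigma k\Lambda)$ coordinate steps solve a system in $G$ to the accuracy needed in Lemma~\ref{lem:solve}. Each step costs $O(\sigma k)$ if we maintain $B_2^\top u$ along with the iterate $u$.

Lemma~\ref{lem:trial} therefore answers each trial with $\Ot(W+k^2)=\Ot(W)$ operations and memory. By a union bound and Lemma~\ref{lem:simulation}, the algorithm follows the ideal trajectory with probability at least $2/3$. Proposition~\ref{prop:energy} then bounds its gap. The number of trials is
\[
 O(\Lambda\Theta Q)=\Ot\bigl(\Theta(\eps^{-2/3}+W^{-1/4}\eps^{-1})\bigr).
\]
As before, we stop any run that would exceed its resource bounds.
\end{proof}

\section{Scope and Remaining Questions}\label{sec:scope}
When $N\ge\eps^{-4/3}$, the optimal number of queries can be achieved with memory and amortized work per query that are, up to logarithms, no more than the size of one oracle response. In this range the query exponent $2/3$ therefore also governs the total cost of matvec algorithms. For explicit dense matrices, methods that read individual rows can be faster, and we claim no improvement there.

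For $N<\eps^{-4/3}$, near-linear memory gives $\Ot(N^{-1/4}\eps^{-1})$ queries, and we do not know whether this tradeoff is necessary. The reduction of Wu and Fang turns an $n$-dimensional indefinite system with condition number $\varkappa$ into a game with $\eps$ of order $1/(\varkappa\sqrt n)$ \cite{WF26}. Removing our $k^2$ term in finite precision would thus give a near-linear-memory solver using $\Ot(\varkappa^{2/3}n^{1/3})$ products. This would beat the Chebyshev bound $O(\varkappa)$ once $\varkappa$ is polynomially larger than $n$.

Our bounds count exact real operations. The systems we solve have polynomially bounded condition numbers, and all tolerances are inverse polynomial, but we have not carried out a bit-level analysis. We have also not optimized constants or logarithms.

Finally, randomization cannot lower the query exponent \cite{WF26}, but we use it to make that exponent affordable. It remains open whether a deterministic algorithm can match Theorem~\ref{thm:main}.

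\end{document}
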